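# Infinitely many rotation domains of conservative Hénon maps and KAM-like theory on crowns

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article deals with the bounded Fatou components of volume preserving complex Hénon maps. Each of them is periodic and is a rotation domain. We prove that their number can be infinite. For every Diophantine Jacobian on the unit circle and every large degree, we construct Hénon maps with infinitely many cycles of Siegel domains and infinitely many cycles of *exotic* rotation domains, that is, of components without periodic points.

These maps are reversed by an anti-holomorphic involution. The result follows from a KAM-like theorem, which linearizes reversible maps on th{\xi^2\eta=\mathrm{const}\}$ near a resonant fixed point, and from a construction which reproduces this situation at infinitely many scales.

## 1. Introduction

The subject of this article is the stable part of the dynamics of complex Hénon maps
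$$f(x,y)=(P(x)-\delta y,\ x),\qquad \deg P\ge2,\quad \delta\in\mathbb C^*.$$
The points with bounded forward and backward orbits form a compact set $K$. The map is *conservative* when its Jacobian $\delta$ has modulus one. In that case, Friedland–Milnor [FM] showed that an open set with bounded forward orbits lies in $K$. We call the components of the interior of $K$ the *Fatou components*. Since volume is preserved, they are all periodic.

Bedford–Smillie [BS] proved that these components are *rotation domains*: the iterates of the return map generate, up to finite index, a torus action. The basic example is a *Siegel domain*, which surrounds a linearizable periodic point. A component with no periodic point is called *exotic*. Ushiki observed such components numerically, and Krikorian [Kr] proved that they exist for quadratic maps, by working near a double resonance. Rotation domains without fixed points were recently found on projective K3 surfaces by Cao [Ca]. Bedford's survey [Be] describes conservative Fatou components and the open problems around them. The problem we address is whether their number must be finite.

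In one variable, Shishikura [Sh] bounded the number of cycles of Fatou components by $2d-2$ in degree $d$. For $|\delta|<1$ finiteness fails, by the phenomenon of infinitely many sinks discovered by Newhouse [Ne] and established in the complex setting by Buzzard [Bu]. That argument uses the fact that a sink survives every small perturbation, which a rotation domain does not. Its multipliers must lie on the unit circle and satisfy an arithmetic condition. Each new cycle thus seems to cost one real equation, and there are only finitely many parameters. The infinitely many elliptic islands of real area preserving Hénon maps (Duarte [Du]) do not answer the question either, since an elliptic point with non-zero twist is never interior to $K$. To our knowledge, no conservative Hénon map with infinitely many Fatou components was known.

Our goal is to construct such maps, with infinitely many components of each of the two kinds.

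The method comes from the work of Stolovitch–Zhao [SZ] on hyperbolic Cauchy–Riemann singularities (see also [St]). They study a holomorphic map near a resonant elliptic fixed point, where it cannot be linearized. They run a KAM scheme on *crowns*, which are thin neighborhoods of the level curves of the resonant monomial $\xi\eta$. An anti-holomorphic reversor keeps the frequency real, so that only small divisors have to be excluded. We apply this idea to the resonant monomial $\xi^2\eta$. For this resonance the dynamics transverse to the curve is an irrational rotation, so a whole crown survives and gives an open set. The reversor solves the infinitely many real equations at once.

Several other ingredients are borrowed. Invariant manifolds born at resonances go back to Pyartli [Py] and Arnold [Ar]. Reversible Hénon maps were used by Ushiki and, together with a KAM argument, in [Kr]. Our iteration uses counterterms as in Moser [Mo]; see [CCL] for maps which multiply a symplectic form by a constant. Section 6 combines Buzzard's use of Runge's theorem, the anti-integrable limit [AA], blenders [BD, Dj], and the classical rescaling near a homoclinic tangency [PT]. The selection of parameters imitates the potential version of Schmidt's game [FSU].

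## 2. Main results

We write $e(t)=e^{2\pi it}$, $\|t\|=\operatorname{dist}(t,\mathbb Z)$ and $\mathbb D_R=\{|x|<R\}$. We use the maximum norm on $\mathbb C^2$. For real numbers, $\beta\in DC(\gamma,\tau)$ and $(\alpha,\beta)\in DC(\gamma,\tau)$ mean respectively
$$\|l\beta\|\ge\gamma|l|^{-\tau}\quad(l\ne0),\qquad \|k\alpha+l\beta\|\ge\gamma(|k|+|l|)^{-\tau}\quad((k,l)\neq0).$$
A number or a pair is *Diophantine* if this holds for some $\gamma,\tau>0$.

Let $\beta\in\mathbb R$, $\kappa=e^{i\pi\beta}$, and let $p$ be a real polynomial. The Hénon maps
$$f_c(x,y)=\big(\kappa(p(x)+c)-\kappa^2y,\ x\big)\tag{2.1}$$
have Jacobian $e(\beta)$. Their orbits $(x_j,x_{j-1})$ are the solutions of
$$\bar\kappa x_{j+1}+\kappa x_{j-1}=p(x_j)+c.\tag{2.2}$$
If $(x_j)$ is a solution for $c$, then $(\bar x_{-j})$ is a solution for $\bar c$. Equivalently, $f_{\bar c}\circ\rho\circ f_c=\rho$, where $\rho(x,y)=(\bar y,\bar x)$.

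The model crown and its rotations are
$$\mathcal C_r=\{(z,w)\in\mathbb C/\mathbb Z\times\mathbb C:\ |\operatorname{Im}z|<r,\ |w|<r\},\qquad L_{\alpha_1,\alpha_2}(z,w)=(z+\alpha_1,\ e(\alpha_2)w).$$
In the next two definitions, $g$ is a holomorphic map and $1,\alpha_1,\alpha_2$ are rationally independent real numbers.

- A *Siegel point* of $g$ is a fixed point near which $g$ is holomorphically conjugate to $(\xi,\eta)\mapsto(e(\alpha_1)\xi,e(\alpha_2)\eta)$.
- An *exotic crown* of $g$ is an injective holomorphic map $\Upsilon:\mathcal C_1\to\mathbb C^2$ with $g\circ\Upsilon=\Upsilon\circ L_{\alpha_1,\alpha_2}$, such that the first coordinate of $\Upsilon(z,0)$ has non-zero Fourier coefficients of indices $1$ and $-2$.

By Lemma 3.1 below, an exotic crown of an iterate of $f_c$ lies in an exotic component.

### 2.1. KAM-like theorem for reversible families close to quadratic maps

For $\theta\in\mathbb R$, put
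$$Q_{\theta,s}(x,y)=\big(e^{i\theta}(x^2+s)-e^{2i\theta}y,\ x\big),$$
$$D_m=2\cos((2m+1)\theta)-2\cos3\theta,\qquad \Gamma(\theta)=\frac1{D_2D_3}+\frac2{D_0D_2}+\frac2{D_0^2}.$$
We call $\theta$ *non-degenerate* if $\theta/\pi\notin\mathbb Q$ and $\Gamma(\theta)\ne0$. As a rational function of $\zeta=e^{i\theta}$, $\Gamma$ is equivalent to $2\zeta^{-6}$ at infinity. Hence it has finitely many zeros.

A holomorphic family $g_s:\mathbb D_{10}^2\to\mathbb C^2$, $s\in\mathbb D_{10}$, is *admissible with Jacobian $e(\beta)$* if there are holomorphic functions $\chi_s$ on $\mathbb D_{10}^2$, with $|\chi_s|\le\frac12$, such that on $g_s^{-1}(\mathbb D_{10}^2)$
$$g_{\bar s}\circ\rho\circ g_s=\rho,\qquad e^{\chi_s\circ g_s-\chi_s}\det Dg_s=e(\beta).\tag{2.3}$$
Let $0<\sigma\le1$. A subset of an interval $J$ is *$\sigma$-thin in $J$* if it is covered by countably many intervals $B$ of positive length with $\sum|B|^\sigma\le\frac1{10}|J|^\sigma$.

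**Theorem 2.1.** *Let $\theta$ be non-degenerate, $0<\sigma\le1$ and $\gamma_1,\tau_1>0$. There are a compact interval $J_*\subset(-10,10)$ of positive length and $\epsilon_*>0$ with the following property. Let $\beta\in DC(\gamma_1,\tau_1)$, and let $g_s$ be admissible with Jacobian $e(\beta)$ and satisfy $|g_s-Q_{\theta,s}|\le\epsilon_*$ for all $s\in\mathbb D_{10}$. Then, for all $s\in J_*$ outside a $\sigma$-thin set, $g_s$ has a Siegel point and an exotic crown in $\mathbb D_2^2$.*

**Remark 2.2.** One may take $g_s=Q_{\theta,s}$. So, for all Diophantine Jacobians but finitely many, the quadratic map has an exotic component for a set of real parameters of positive measure.

*Sketch of proof of Theorem 2.1.* For one value of $s$, the map $Q_{\theta,s}$ has a fixed point with multipliers $\lambda$ and $\lambda^{-2}$. For nearby $s$, a truncated normal form preserves one curve $\{\xi^2\eta=\omega\}$, because $\Gamma(\theta)\neq0$. On a crown around this curve, $g_s$ is very close to a rotation. A KAM scheme gives, for each Diophantine rotation, a complex parameter at which $g_s$ is conjugate to it. Reversibility shows that this parameter is real.

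### 2.2. Fatou components of conservative Hénon maps

Let $I=[-3.1,-2.9]$.

**Theorem 2.3.** *For every sufficiently large $d$, there is a real polynomial $p$ of degree $d$ with the following property. For every Diophantine $\beta$, there is a dense set of $c\in I$ for which the conservative Hénon map (2.1) has infinitely many cycles of Siegel domains and infinitely many cycles of exotic rotation domains.*

**Remark 2.4.** The degree comes from Runge's theorem and is not explicit. We do not prove Theorem 2.3 for quadratic maps or for Liouville Jacobians.

The theorem follows from Theorem 2.1 and the next proposition, which is proved in Section 6. It provides approximate copies of the quadratic family near every parameter, with a lower bound on their size.

**Proposition 2.5.** *There are $\Lambda\ge2$, finitely many pairwise disjoint closed discs $\Delta_0$ and $\Delta_v$ $(v\in V)$, and real polynomials $p$ of every large degree, with the following property. Let $\beta\in\mathbb R$ and $\epsilon>0$. For every sufficiently large odd $n$ and every $c_0\in I$, there are a real affine function $c(s)$, an admissible family $g_s$ with Jacobian $e(n\beta)$, and injective holomorphic maps $\Psi_s:\mathbb D_{200}^2\to\mathbb C^2$, such that for $s\in\mathbb D_{10}$:*

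1. *$|c(s)-c_0|\le3^{-n}$ and $|c'(s)|\ge(2\Lambda)^{-2n}$;*
2. *on $\mathbb D_{10}^2$, one has $|g_s-Q_{n\pi\beta,s}|\le\epsilon$ and $f_{c(s)}^n\circ\Psi_s=\Psi_s\circ g_s$;*
3. *the first coordinate of $\Psi_s(x,y)$ is a non-constant affine function of $x$, with values in $\Delta_0$;*
4. *for $0<j<n$, the first coordinate of $f^j_{c(s)}\circ\Psi_s$ maps $\mathbb D_{10}^2$ into one disc $\Delta_v$, $v\in V$.*

*Proof of Theorem 2.3.* Let $\beta\in DC(\gamma_0,\tau_0)$.

**Choice of the periods.** Fix an odd $n_0>0$ such that $\theta=n_0\pi\beta$ is non-degenerate. Let $\mathcal P$ be the set of integers $n=n_0+2q$ with $q\geq1$ and $\|q\beta\|\le1/q$. It is infinite, and $e^{in\pi\beta}\to e^{i\theta}$ along $\mathcal P$.

Let $n\in\mathcal P$ and $l\ge1$. If $q\ge4l(n_0l)^{\tau_0}/\gamma_0$, then
$$\|ln\beta\|\ge\|ln_0\beta\|-2l/q\ge\tfrac12\gamma_0(n_0l)^{-\tau_0}.$$
Otherwise $n=O(l^{\tau_0+1})$, and we use $\|ln\beta\|\ge\gamma_0(ln)^{-\tau_0}$. Hence all the numbers $n\beta$, $n\in\mathcal P$, lie in a single class $DC(\gamma_1,\tau_1)$, with $\tau_1=\tau_0(\tau_0+2)$.

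Fix $\sigma>0$ with $(2\Lambda)^{4\sigma}<2$, and take $J_*,\epsilon_*$ from Theorem 2.1. For large $n\in\mathcal P$, that theorem applies to the families given by Proposition 2.5 with $\epsilon=\epsilon_*/2$.

**Choice of the parameter.** For a countable family $\mathcal B$ of intervals, let $\Sigma_{\mathcal B}(J)$ be the sum of $|B|^\sigma$ over the $B\in\mathcal B$ which meet $J$. Start with any compact interval $J_0\subset I$ of positive length and with $\mathcal B_0=\emptyset$. We construct nested compact intervals $J_k$ and increasing families $\mathcal B_k$ such that
$$\Sigma_{\mathcal B_k}(J_k)\le\tfrac15|J_k|^\sigma.\tag{2.4}$$

By (2.4), a member of $\mathcal B_k$ which meets $J_k$ has length at most $|J_k|/5$. It cannot meet both outer thirds of $J_k$. So one of these thirds carries at most half of the sum, and it satisfies (2.4) again because $3^\sigma<2$. Repeating this $m$ times gives an interval $J'\subset J_k$ with
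$$|J'|=3^{-m}|J_k|,\qquad \Sigma_{\mathcal B_k}(J')\le2^{-m}.$$
Choose $m$ so that $n_{k+1}=2m+1$ is a large element of $\mathcal P$, greater than $n_k$. Apply Proposition 2.5 with this period and with $c_0$ the midpoint of $J'$. Put $J_{k+1}=c(J_*)$. For $m$ large, item 1 gives $J_{k+1}\subset J'$ and
$$|J_{k+1}|^\sigma\ge|J_*|^\sigma(2\Lambda)^{-(4m+2)\sigma}\ge10\cdot2^{-m}.$$
Define $\mathcal B_{k+1}$ by adding to $\mathcal B_k$ the images under $c$ of the intervals which cover the thin set of Theorem 2.1. Then (2.4) holds for $k+1$.

Let $c_\infty$ be the common point of the $J_k$. It lies in no member $B$ of any $\mathcal B_k$. Otherwise (2.4) would give $|B|^\sigma\le|J_j|^\sigma$ for all large $j$, whereas $|B|>0$.

**Conclusion.** Let $f=f_{c_\infty}$ and $n=n_k$ with $k\ge1$. By Theorem 2.1 and items 2 and 3, $f^n$ has a Siegel point and an exotic crown, both in $\Psi_s(\mathbb D_2^2)$. By Lemma 3.1, they lie in a Siegel domain and in an exotic component.

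Let $\Omega$ be one of these two components, and let $P$ be the Siegel point or a point of the crown. Let $0<j<n$. The first coordinates of the $f^n$-orbit of $P$ stay in $\Delta_0$, and those of the $f^n$-orbit of $f^j(P)$ stay in a disjoint disc. By Lemma 3.1(i), $f^j(P)\notin\Omega$. So $\Omega$ has exact period $n_k$, and distinct values of $k$ give distinct cycles. ∎

The remaining sections contain the proofs. Section 3 gathers two elementary lemmas. In Section 4 we prove an abstract KAM-like theorem, which yields Theorem 2.1 in Section 5. Proposition 2.5 is proved in Section 6. The main step of the KAM scheme is carried out in Section 7.

## 3. Preliminaries and notations

### 3.1. Basic properties of rotation domains

**Lemma 3.1.** *Let $f$ be of the form (2.1). A Siegel point or an exotic crown of $f^n$ lies in a Fatou component $\Omega=f^n(\Omega)$. Moreover:*

*(i) if the first coordinates of the forward $f^n$-orbits of two points of $\Omega$ stay in closed discs $\Delta$ and $\Delta'$ respectively, then $\Delta\cap\Delta'\ne\emptyset$;*

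*(ii) in the case of an exotic crown, $\Omega$ contains no periodic point.*

*Proof.* On the open set where $f^n$ is conjugate to a rotation, all orbits are bounded. This gives $\Omega$. Since $\Omega$ is bounded, Montel's theorem applies to averages of the functions $x\circ f^{kn}$.

(i) Let $x^{[0]}$ be a limit point of $\frac1N\sum_{k<N}x\circ f^{kn}$. By equidistribution, it is constant on the open set above, hence on $\Omega$. By convexity, its value lies in both discs.

(ii) For $m\in\{1,-2\}$, let $x^{[m]}$ be a limit point of $\frac1N\sum_{k<N}e(-km\alpha_1)\,x\circ f^{kn}$. Then
$$x^{[m]}\circ f^n=e(m\alpha_1)x^{[m]},\qquad x^{[m]}\circ\Upsilon(z,w)=\hat x_m\,e(mz),$$
where $\hat x_m\ne0$ is the Fourier coefficient in the definition of an exotic crown. So $(x^{[1]})^2x^{[-2]}$ is a non-zero constant on $\Omega$, and $x^{[1]}$ has no zero. As $\alpha_1$ is irrational, the first relation excludes periodic points. ∎

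### 3.2. Diophantine sets

**Lemma 3.2.** *Let $0<\sigma\le1$, $\tau\ge4/\sigma$, $0<\gamma<\frac12$ and $\beta\in DC(\gamma,\tau)$. In an interval of length at most $1$, the set of $\alpha$ such that $(\alpha,\beta)\notin DC(\gamma,\tau)$ is covered by intervals $B$ with $\sum|B|^\sigma\le40\gamma^\sigma$ and $\sum|B|\le40\gamma$.*

*Proof.* Only pairs $(k,l)$ with $k\ne0$ matter. At most $4N$ of them have $|k|+|l|=N$. Each excludes at most $N+2$ intervals, of length at most $2\gamma N^{-\tau}$. Finally, $8\sum_{N\ge1}(N+2)N^{-3}<40$. ∎

We also use Siegel's theorem [Ar, §28]: a holomorphic germ of $(\mathbb C^2,0)$ with multipliers $e(\alpha_1),e(\alpha_2)$, where $(\alpha_1,\alpha_2)$ is Diophantine, is holomorphically linearizable.

Maps between crowns are identified with their lifts to $\mathbb C^2$. When two such maps are said to be close, their difference is $1$-periodic in $z$.

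## 4. An abstract KAM-like theorem

**Theorem 4.1.** *For each $\tau>0$ there is $C_*\ge1$ with the following property. Let $a_0,\beta\in\mathbb R$, $0<\gamma\le\ell\le\frac1{100}$ and $0<C_*\varepsilon/\gamma\le10^{-3}$. Let $F_a:\mathcal C_3\to\mathcal C_4$, for $a\in\mathbb C$ with $|a-a_0|<2\ell$, be a holomorphic family such that:*

*(A) $|F_a-L_{a,\beta}|\le\varepsilon$;*

*(B) $e^{\psi_a\circ F_a-\psi_a}\det DF_a=e(\beta)$, where $\psi_a$ is holomorphic on $\mathcal C_4$ and $|\psi_a|\le1$;*

*(C) $F_{\bar a}\circ R_a\circ F_a=R_a$ on $\mathcal C_1$, where $R_a$ is continuous on $\mathcal C_2$ and $|R_a(z,w)-(-\bar z,\bar w)|\le\frac1{10}$.*

*Let $\mathcal A=\{\alpha\in[a_0-\ell,a_0+\ell]:(\alpha,\beta)\in DC(\gamma,\tau)\}$. For each $\alpha\in\mathcal A$ there are a real number $a(\alpha)$ and a holomorphic map $H_\alpha$ on $\mathcal C_2$ with*
$$F_{a(\alpha)}\circ H_\alpha=H_\alpha\circ L_{\alpha,\beta},\qquad |a(\alpha)-\alpha|\le4\varepsilon,\qquad |H_\alpha-\mathrm{Id}|\le C_*\varepsilon/\gamma.$$
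*The function $\alpha\mapsto a(\alpha)$ is $2$-Lipschitz.*

### 4.1. Iteration argument

Fix $(\alpha,\beta)\in DC(\gamma,\tau)$ with $\gamma\le1$. Put $L=L_{\alpha,\beta}$, $q=2^{-\tau-4}$, and $T_t(z,w)=(t_1,t_2w)$ for $t\in\mathbb C^2$. A *family of size $(r,\varepsilon)$* is a family
$$\mathcal F_t=L+T_t+\phi(\cdot,t),$$
where $\phi$ is holomorphic on $\mathcal C_r\times\mathbb D_{8\varepsilon}^2$ and $|\phi|\le\varepsilon$.

**Proposition 4.2 (Main step).** *There is $C_1=C_1(\tau)\ge108$ with the following property. Let $2\le r-4\varsigma<r\le3$, let $\mathcal F$ have size $(r,\varepsilon)$, and assume*
$$\mu:=C_1\gamma^{-1}\varsigma^{-\tau-3}\varepsilon\le q/48.$$
*Then there are a family $\mathcal F^+$ of size $(r-4\varsigma,q\varepsilon)$, a holomorphic map $\Pi:\mathbb D^2_{8q\varepsilon}\to\{|t|\le4\varepsilon\}$, and holomorphic maps $G_t$ on $\mathcal C_{r-\varsigma}$, such that $|G_t-\mathrm{Id}|\le\mu\varsigma$, $|DG_t-\mathrm{Id}|\le\mu$ and*
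$$\mathcal F_{\Pi(t)}\circ G_t=G_t\circ\mathcal F^+_t\quad\text{on }\mathcal C_{r-4\varsigma}.$$

The proof is given in Section 7. We set $C_*=8^{\tau+3}C_1/q$.

**Proposition 4.3 (Iteration scheme).** *Let $\mathcal F$ have size $(3,\varepsilon)$, with $C_*\varepsilon/\gamma\le10^{-3}$. There are $t$ with $|t|\le4\varepsilon$ and a holomorphic map $H$ on $\mathcal C_2$ such that $\mathcal F_t\circ H=H\circ L$ and $|H-\mathrm{Id}|\le C_*\varepsilon/\gamma$.*

*Proof.* Put $r_\nu=2+2^{-\nu}$, $\varsigma_\nu=2^{-\nu-3}$ and $\varepsilon_\nu=q^\nu\varepsilon$. Then $\mu_\nu=2^{-\nu}qC_*\varepsilon/\gamma\le q/48$. Proposition 4.2 therefore produces families $\mathcal F^\nu$ of size $(r_\nu,\varepsilon_\nu)$ and maps $\Pi_\nu$, $G^\nu_t$ for all $\nu$.

By compactness, there are $t^\nu$ with $|t^\nu|\le4\varepsilon_\nu$ and $t^\nu=\Pi_\nu(t^{\nu+1})$. The maps $H_\nu=G^0_{t^1}\circ\dots\circ G^{\nu-1}_{t^\nu}$ are defined on $\mathcal C_{r_\nu}$, with derivatives bounded by $\prod(1+\mu_j)\le2$. So they converge uniformly on $\mathcal C_2$, to a map $H$ with $|H-\mathrm{Id}|\le\sum\mu_\nu\varsigma_\nu\le C_*\varepsilon/\gamma$. We conclude by passing to the limit in $\mathcal F_{t^0}\circ H_\nu=H_\nu\circ\mathcal F^\nu_{t^\nu}$. ∎

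### 4.2. Proof of Theorem 4.1

Let $\alpha\in\mathcal A$. By (A), the family $\mathcal F_t=F_{\alpha+t_1}+(0,t_2w)$ has size $(3,\varepsilon)$. Take $t$ and $H$ from Proposition 4.3, and put $a=\alpha+t_1$.

**The counterterm $t_2$ vanishes.** For $0\le\vartheta\le1$, put $F^\vartheta=F_a+(0,\vartheta t_2w)$. On $\mathcal C_1$, define
$$j_\vartheta=\psi_a\circ F^\vartheta-\psi_a+\log\big(e(-\beta)\det DF^\vartheta\big),$$
with the principal logarithm. By (B), $j_0\in2\pi i\mathbb Z$. Since $|j_0|<3$, we get $j_0=0$. If $F_{a,1}$ denotes the first component of $F_a$, then
$$\partial_\vartheta j_\vartheta=t_2\Big(w\,(\partial_w\psi_a)\circ F^\vartheta+\frac{\partial_zF_{a,1}}{\det DF^\vartheta}\Big).$$
On the circle $H(\mathbb R/\mathbb Z\times\{0\})$ we have $|w|\le10^{-3}$. There, Cauchy's estimates give
$$|j_1-e(-\beta)t_2|\le|t_2|/2.$$
On the other hand, $F^1\circ H=H\circ L$ gives $j_1\circ H=k\circ L-k$, with $k=\psi_a\circ H+\log\det DH$. So $j_1\circ H$ has mean zero on $\mathbb R/\mathbb Z\times\{0\}$. Hence $t_2=0$, and $F_a\circ H=H\circ L_{\alpha,\beta}$.

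**Comparison of parameters.** Let $|a'-a_0|\le\frac32\ell$. Suppose that $F_{a'}$ has a forward orbit $P_k$ in $\mathcal C_{1/2}$ whose lifted first coordinates satisfy $z_k/k\to\alpha'$. We claim that
$$|a'-a|\le2|\alpha'-\alpha|.\tag{4.1}$$
The map $H$ is injective on $\mathcal C_{3/2}$, and its inverse is defined on $\mathcal C_1$. The first component $Z$ of this inverse satisfies $|DZ-(1,0)|\le\frac1{100}$, and $Z\circ F_a=Z+\alpha$ on $\mathcal C_{1/2}$. By (A) and Cauchy's estimate in the parameter,
$$|F_{a'}-F_a-(a'-a,0)|\le\tfrac1{100}|a'-a|.$$
It follows that
$$|Z(P_{k+1})-Z(P_k)-\alpha-(a'-a)|\le\tfrac12|a'-a|.$$
Since $Z-z$ is bounded, averaging over $k$ proves (4.1).

**The parameter is real.** By (C), the points $P_k=R_a(H(-k\alpha,0))$ form an orbit of $F_{\bar a}$ in $\mathcal C_{1/2}$, with $z_k/k\to\alpha$. So (4.1) gives $\bar a=a$. We put $a(\alpha)=a$ and $H_\alpha=H$. Applied to the orbit $H_{\alpha'}(k\alpha',0)$, inequality (4.1) gives the Lipschitz bound. ∎

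## 5. Proof of Theorem 2.1

### 5.1. Preliminary normalization

Write $Q_s=Q_{\theta,s}$ and
$$s=2\cos\theta\cos\varphi-\cos^2\varphi,$$
where $\varphi$ is complex and close to $3\theta$. At $\varphi=3\theta$ we have $ds/d\varphi\ne0$, because $\theta/\pi$ is irrational. The point $(\cos\varphi,\cos\varphi)$ is fixed by $Q_s$. Its multipliers are $e^{iA_0}$ and $e^{iB_0}$, where
$$A_0=\theta-\varphi,\qquad B_0=\theta+\varphi,\qquad 2A_0+B_0=3\theta-\varphi.$$
Put $u=\xi^2\eta$, and let $O_{10}$ denote terms of order at least $10$ in $(\xi,\eta)$.

**Lemma 5.1.** *There are a polynomial $X=\cos\varphi+\xi+\eta+\sum_{2\le j+k\le9}X_{jk}\xi^j\eta^k$ and a vector field*
$$\mathcal V=A(u)\,\xi\partial_\xi+B(u)\,\eta\partial_\eta,\qquad A=A_0+A_1u+A_2u^2,\quad B=B_0+B_1u+B_2u^2,$$
*with coefficients holomorphic in $\varphi$ near $3\theta$ and real for real $\varphi$, such that*
$$2\cos(\mathcal V-\theta)X=X^2+s+O_{10}.\tag{5.1}$$
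*At $\varphi=3\theta$, one has $A_1=2\Gamma(\theta)/\sin3\theta$ and $B_1=-3\Gamma(\theta)/\sin3\theta$.*

*Proof.* We regard $\mathcal V$ as a linear operator on jets of order $9$. Equation (5.1) holds in degrees $0$ and $1$, and we solve it degree by degree.

In the equation for $\xi^j\eta^k$, the unknown $X_{jk}$ is multiplied by $2\cos(jA_0+kB_0-\theta)-2\cos\varphi$. At $\varphi=3\theta$ this factor is $D_{j-2k}$. It vanishes only if $j-2k\in\{1,-2\}$, that is, for the monomials $\xi u^m$ and $\eta u^m$.

For these monomials, with $m\geq1$, we put $X_{jk}=0$ and solve for $A_m$ and $B_m$. The coefficient $A_m$ first occurs in degree $3m+1$, and there only in the equation for $\xi u^m$. It is multiplied by the divided difference of $t\mapsto2\cos(t-\theta)$ at the points $A_0$ and $A_0+m(2A_0+B_0)$, as one checks on powers of $\mathcal V$. At $\varphi=3\theta$ this factor is $2\sin3\theta\ne0$. For $B_m$ and $\eta u^m$, the factor is likewise $-2\sin3\theta$. All the equations are real for real $\varphi$, which proves the first assertion.

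Now let $\varphi=3\theta$. Since $D_m=D_{-1-m}$, degrees $2$ and $3$ give
$$X_{20}=\frac1{D_2},\qquad X_{11}=\frac2{D_0},\qquad X_{02}=\frac1{D_3},$$
$$X_{30}=\frac{2X_{20}}{D_3},\qquad X_{21}=\frac{2X_{20}+2X_{11}}{D_0},\qquad X_{12}=\frac{2X_{02}+2X_{11}}{D_2}.$$
The equations for $\xi^3\eta$ and $\xi^2\eta^2$ are then
$$2A_1\sin3\theta=2X_{30}+2X_{21}+2X_{20}X_{11}=4\Gamma,$$
$$-2B_1\sin3\theta=2X_{12}+2X_{21}+2X_{20}X_{02}+X_{11}^2=6\Gamma.\qquad∎$$

Let $\mathcal N$ be the time-one map of $i\mathcal V$, and put $\Phi_\varphi=(X,X\circ\mathcal N^{-1})$. The two multipliers are distinct, so $\Phi_\varphi$ is a biholomorphism near $0$, uniformly in $\varphi$. We have $X\circ\mathcal N^{\pm1}=e^{\pm i\mathcal V}X$. Complex conjugation changes $\mathcal N$ into $\mathcal N^{-1}$ and $\varphi$ into $\bar\varphi$. Hence (5.1) gives
$$Q_s\circ\Phi_\varphi=\Phi_\varphi\circ\mathcal N+O_{10},\qquad \rho\circ Q_s\circ\Phi_\varphi(\xi,\eta)=\Phi_{\bar\varphi}(\bar\xi,\bar\eta)+O_{10}.\tag{5.2}$$

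Note that $\mathcal Vu=(2A+B)u$. At $\varphi=3\theta$ we have $2A_1+B_1=A_1/2\ne0$. So $2A+B$ has a unique small zero $\omega=\omega(\varphi)$, and $\mathcal N$ preserves the curve $\{\xi^2\eta=\omega\}$. Put $a=A(\omega)/2\pi$. Up to $O(|\varphi-3\theta|^2)$,
$$\omega=\frac{2(\varphi-3\theta)}{A_1},\qquad 2\pi a=-2\theta+(\varphi-3\theta).$$
Thus $\varphi$, $s$ and $\omega$ are locally invertible holomorphic functions of $a$ near $-\theta/\pi$, and they are real for real $a$.

### 5.2. Application of the KAM-like theorem

Let $\tau=\max(\tau_1,4/\sigma)$. For small $r>0$, put
$$\ell=r^3,\qquad \gamma=r^4,\qquad \epsilon_*=r^{10},\qquad a_0=-\theta/\pi+3\ell.$$
The implied constants below depend only on $\theta$ and $\tau$. For $|a-a_0|<2\ell$, the number $|\omega|$ is comparable to $r^3$.

We parametrize a crown around $\{\xi^2\eta=\omega\}$ by the injective map $\Xi_a:\mathcal C_4\to\mathbb C^2$ defined by
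$$\xi=r\,e(z),\qquad \xi^2\eta=\omega+r^5w\,e(z).$$
On this crown, $|\xi|$ and $|\eta|$ are comparable to $r$. The Jacobian of $\Xi_a$ is the constant $2\pi ir^4$, and $\Xi_{\bar a}(-\bar z,\bar w)=\overline{\Xi_a(z,w)}$. An error $O(r^{10})$ in $(\xi,\eta)$ is an error $O(r^7)$ in $(z,w)$.

In these coordinates, the flow of $i\mathcal V$ is
$$\dot z=a+O(r^5),\qquad \dot w=i(b-2\pi a)w+O(r^5),\qquad b=\omega\,(2A+B)'(\omega)=O(r^3).$$
Put $\Theta_a=\Phi_\varphi\circ\Xi_a$, and define on $\mathcal C_3$
$$F_a=\Theta_a^{-1}\circ g_s\circ\Theta_a,\qquad R_a=\Theta_{\bar a}^{-1}\circ\rho\circ g_s\circ\Theta_a.$$
Since $\operatorname{Im}a=O(r^3)$, the flow carries $\mathcal C_3$ into $\mathcal C_{7/2}$ up to time one. By (5.2), both maps are therefore well defined, and
$$F_a(z,w)=(z+a,\ \lambda w)+O(r^5),\qquad R_a(z,w)=(-\bar z,\bar w)+O(r^5),$$
where $\lambda=e^{i(b-2\pi a)}$.

The first identity in (2.3) gives (C). The second gives (B), with
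$$\psi_a=\chi_s\circ\Theta_a+\log\frac{(\det D\Phi_\varphi)\circ\Xi_a}{\det D\Phi_\varphi(0)}.$$
For $z$ real and $w=0$, condition (B) reads
$$\exp\big(\psi_a(z+a,0)-\psi_a(z,0)+O(r^5)\big)=e(\beta)/\lambda.$$
The exponent is continuous, hence constant in $z$, and its mean is $O(r^5)$. So $\lambda=e(\beta)+O(r^5)$, and (A) holds with $\varepsilon=O(r^5)$. Since $\varepsilon/\gamma=O(r)$, Theorem 4.1 applies for small $r$.

Let $\alpha\in\mathcal A$ and $a=a(\alpha)$. The map $\Upsilon=\Theta_a\circ H_\alpha$ is injective on $\mathcal C_1$, and $g_s\circ\Upsilon=\Upsilon\circ L_{\alpha,\beta}$. As $H_\alpha=\mathrm{Id}+O(r)$, the first coordinate of $\Upsilon(z,0)$ is
$$\cos\varphi+r\,e(z)+\omega r^{-2}e(-2z)+O(r^2).$$
Its Fourier coefficients of indices $1$ and $-2$ have modulus comparable to $r$. So $\Upsilon$ is an exotic crown.

It remains to estimate the set of parameters. For small $r$ we have $\gamma\le\gamma_1$, so Lemma 3.2 applies. In particular, $\mathcal A$ has points within $\ell/4$ of both ends of $[a_0-\ell,a_0+\ell]$. Extend $a(\cdot)$ to a real $2$-Lipschitz function on this interval. Its image contains $[a_0-\ell/2,a_0+\ell/2]$. Let $J_*$ be the corresponding interval of parameters $s$. It does not depend on $g$ or $\beta$, and its length is comparable to $r^3$.

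The parameters in $J_*$ without an exotic crown are covered by Lipschitz images of the intervals of Lemma 3.2. After enlarging these images to positive length, we get a cover with
$$\sum|B|^\sigma=O(r^{4\sigma})\le\tfrac1{20}|J_*|^\sigma\tag{5.3}$$
for small $r$.

### 5.3. Linearization at the fixed point

At $\varphi=3\theta$, the multipliers $e^{-2i\theta}$ and $e^{4i\theta}$ are distinct and different from $1$. So, for small $r$ and for $s$ in a fixed small disc containing $J_*$, the map $g_s$ has a unique fixed point near $(\cos\varphi,\cos\varphi)$. Its multipliers $\lambda_1(s),\lambda_2(s)$ are holomorphic and close to $e^{iA_0},e^{iB_0}$. In particular $\lambda_1$ is not constant.

Let $s$ be real. By (2.3) and uniqueness, $\rho$ fixes this point, and the set of multipliers is invariant under $\lambda\mapsto1/\bar\lambda$. Since $1/\bar\lambda_1$ is close to $\lambda_1$ and not to $\lambda_2$, we get $|\lambda_1|=1$. Also $\lambda_1\lambda_2=e(\beta)$ by (2.3). Thus
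$$\lambda_1=e(\alpha_1(s)),\qquad \lambda_2=e(\beta-\alpha_1(s)),$$
with $\alpha_1$ real analytic and non-constant.

Let $\gamma\to0$ in Lemma 3.2. We see that the $\alpha$ for which $(\alpha,\beta)$ is not Diophantine form a set of zero $\sigma$-dimensional Hausdorff measure. The same holds for its preimage under $\alpha_1$, which is locally bi-Lipschitz off a discrete set. We cover the part of this preimage in $J_*$ by intervals with $\sum|B|^\sigma\le\frac1{20}|J_*|^\sigma$. Outside them, Siegel's theorem gives a Siegel point. Together with (5.3), this proves Theorem 2.1. ∎

## 6. Return maps near symmetric tangencies

In this section we prove Proposition 2.5. In Subsections 6.1–6.3, the implied constants are absolute.

### 6.1. Choice of the polynomial

For a large integer $N$, put $\Lambda=80N$ and
$$V=\{(1+j/N)\,e(k/N):\ 0\le j\le N,\ 0\le k<N\}.$$
The discs $\Delta_v=\{|x-v|\le20/\Lambda\}$, $v\in V\cup\{0\}$, are pairwise disjoint and lie in $\mathbb D_3$.

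**Lemma 6.1.** *If $|\zeta|=1$ and $y\in[1,2]$, there is $v\in V$ with $\operatorname{Re}(\zeta v)=y+O(\Lambda^{-3/2})$.*

*Proof.* Choose a radius $R=1+j/N$ in $[y,y+1/N]$. Then $y=R\cos\vartheta$ with $\vartheta=O(N^{-1/2})$. Take $v\in V$ of modulus $R$ such that $\arg(\zeta v)$ is within $\pi/N$ of $\vartheta$. ∎

By Runge's theorem, there is a polynomial $p$ such that
$$\|p(x)-x^2\|_{C^2(\Delta_0)}<\Lambda^{-2},\qquad \|p(x)-\Lambda(x-v)\|_{C^2(\Delta_v)}<\Lambda^{-2}\quad(v\in V).\tag{6.1}$$
Since $\overline V=V$, we may replace $p(x)$ by its average with $\overline{p(\bar x)}$, and so take $p$ real. Adding a small real multiple of $x^d$ gives every larger degree. We only use (6.1).

### 6.2. Orbits with prescribed itinerary

Let $\mathbf v=(v_1,\dots,v_m)\in V^m$, $t,y\in\mathbb D_3$ and $c\in\mathbb D_4$. We look for a solution of (2.2), for $1\le j\le m$, with
$$x_0=t,\qquad x_j\in\Delta_{v_j},\qquad x_{m+1}=y.$$
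By (6.1), $p$ is injective on each $\Delta_v$, $v\in V$, and has an inverse branch $p_v^{-1}:\mathbb D_{10}\to\Delta_v$ with derivative at most $2/\Lambda$. The equations become $x_j=p_{v_j}^{-1}(\bar\kappa x_{j+1}+\kappa x_{j-1}-c)$. By contraction they have a unique solution, which is holomorphic in $(t,y,c)$. Put
$$S_{\mathbf v}(t,y,c)=\bar\kappa x_1,\qquad U_{\mathbf v}(t,y,c)=\kappa x_m.$$
Let $M=M(t,y,c)$ be the tridiagonal matrix with diagonal entries $p'(x_j)$, upper entries $-\bar\kappa$ and lower entries $-\kappa$.

**Lemma 6.2.** *For $m\ge1$, one has $|\partial_tS_{\mathbf v}|,|\partial_cS_{\mathbf v}|\le2/\Lambda$, and*
$$\partial_yS_{\mathbf v}=\frac{\bar\kappa^{m+1}}{\det M},\qquad \partial_tU_{\mathbf v}=\frac{\kappa^{m+1}}{\det M},\qquad (\Lambda/2)^m\le|\det M|\le(2\Lambda)^m,\tag{6.2}$$
$$|d\log\det M|\le\Lambda^{-2}\big(|dt|+|dy|+m|dc|\big).\tag{6.3}$$

*Proof.* The rows and columns of $M-\Lambda\,\mathrm{Id}$ have absolute sums at most $3$. So the eigenvalues of $M$ are within $3$ of $\Lambda$, and $\|M^{-1}\|\le2/\Lambda$ on $\ell^1$ and on $\ell^\infty$. Differentiating (2.2) gives
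$$M\,dx=\kappa\,dt\,\mathbf e_1+\bar\kappa\,dy\,\mathbf e_m-dc\,(1,\dots,1).$$
The first bounds follow, and Cramer's rule gives (6.2). Finally,
$$d\log\det M=\sum_j(M^{-1})_{jj}\,p''(x_j)\,dx_j,$$
where $|p''(x_j)|\le\Lambda^{-2}$ and $\sum|dx_j|\le|dt|+|dy|+m|dc|$. This gives (6.3). ∎

For the empty word we put $S_\emptyset=\bar\kappa y$ and $\det M=1$.

### 6.3. Density of tangencies

For real $t\in\Delta_0$, real $c\in\mathbb D_4$ and $y\in\mathbb D_3$, put
$$E_{\mathbf v}(t,y,c)=p(t)+c-2\operatorname{Re}S_{\mathbf v}(t,y,c),\qquad E^{\min}_{\mathbf v}(c)=\min_{t\in\Delta_0\cap\mathbb R}E_{\mathbf v}(t,0,c).$$

**Lemma 6.3.** *If $N$ is large, then for every $c_0\in I$ and $m\ge0$ there is $\mathbf v\in V^m$ with $|E_{\mathbf v}^{\min}(c_0)|\le4(2/\Lambda)^m$.*

*Proof.* We omit $c_0$ from the notation. Put
$$b_{\mathbf v}=-2\partial_yS_{\mathbf v}(0,0),\qquad h_{\mathbf v}=-E^{\min}_{\mathbf v}/|b_{\mathbf v}|.$$
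By (6.2), it is enough to find words of every length with $h_{\mathbf v}\in[\frac54,\frac74]$. The empty word qualifies, since $h_\emptyset=-c_0/2+O(\Lambda^{-2})$.

Suppose that $\mathbf v\in V^m$ qualifies. By (6.2) and (6.3),
$$E_{\mathbf v}(t,y)=E_{\mathbf v}(t,0)+\operatorname{Re}(b_{\mathbf v}y)+O(\Lambda^{-2}|b_{\mathbf v}|).\tag{6.4}$$
Append a letter $v$, and consider the solution for the word $\mathbf vv$ with boundary values $t$ and $0$. Its last equation is $p(x_{m+1})=\kappa x_m-c_0$. Hence, with the convention $v_0=0$,
$$x_{m+1}=v+y_0+O(\Lambda^{-2}),\qquad y_0=(\kappa v_m-c_0)/\Lambda.$$
The number $y_0$ depends neither on $v$ nor on $t$.

By uniqueness, $S_{\mathbf vv}(t,y)=S_{\mathbf v}(t,x_{m+1}(t,y))$. Moreover, $\partial_yx_{m+1}$ is $\bar\kappa$ times the last diagonal entry of $M^{-1}$, and this entry is $\Lambda^{-1}+O(\Lambda^{-2})$. With (6.3), this gives $|b_{\mathbf v}|/|b_{\mathbf vv}|=\Lambda+O(1)$.

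Put $\zeta=b_{\mathbf v}/|b_{\mathbf v}|$. Substitute $y=x_{m+1}$ in (6.4) and minimize over $t$. We obtain
$$h_{\mathbf vv}=\big(\Lambda+O(1)\big)\big(h_{\mathbf v}-\operatorname{Re}(\zeta y_0)-\operatorname{Re}(\zeta v)+O(\Lambda^{-2})\big).$$
For large $N$, the number $h_{\mathbf v}-\operatorname{Re}(\zeta y_0)-\frac3{2\Lambda}$ lies in $[1,2]$. Choose $v$ by applying Lemma 6.1 to it. Then $h_{\mathbf vv}=\frac32+O(\Lambda^{-1/2})$, which lies in $[\frac54,\frac74]$. ∎

We now fix a large $N$. Let $n=2m+1$ be large, and let $\mathbf v$ be given by Lemma 6.3. Consider the symmetric word
$$\mathbf w=(v_1,\dots,v_m,\bar v_m,\dots,\bar v_1)\in V^{n-1},$$
and let $S,U,E,M$ refer to $\mathbf w$.

**Lemma 6.4.** *There are real $t_*,c_*$ with $|t_*|\le3/\Lambda$ and $c_*=c_0+O((2/\Lambda)^m)$ such that, at the point $(t_*,t_*,c_*)$,*
$$E=0,\qquad \partial_tE=0,\qquad b_1:=\tfrac12\partial_t^2E=1+O(\Lambda^{-1}),\qquad b_2:=\partial_cE=1+O(\Lambda^{-1}).$$

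*Proof.* By (6.1), Lemma 6.2 and Cauchy's estimates, for real $t,y\in\Delta_0$ we have
$$|\partial_tE-2t|\le5/\Lambda,\qquad \partial_t^2E=2+O(\Lambda^{-1}),\qquad \partial_t\partial_yE=O(\Lambda^{-1}),\qquad \partial_cE=1+O(\Lambda^{-1}).$$
So the equation $(\partial_tE)(t,t,c)=0$ has a unique real solution $t(c)\in\Delta_0$. It is continuous in $c$, and $|t(c)|\le3/\Lambda$. By convexity and (6.2),
$$E(t(c),t(c),c)=\min_tE(t,t(c),c)=E^{\min}_{\mathbf w}(c)+O((2/\Lambda)^m).$$
The function $E_{\mathbf w}^{\min}$ is increasing, with slope at least $\frac12$. Since $E(t,0,c_0)=E_{\mathbf v}(t,x_{m+1},c_0)$, estimate (6.2) and Lemma 6.3 give $E^{\min}_{\mathbf w}(c_0)=O((2/\Lambda)^m)$. The intermediate value theorem gives $c_*$, and we take $t_*=t(c_*)$. ∎

### 6.4. Rescaling and proof of Proposition 2.5

The implied constants may now depend on $p$ and $\Lambda$, but not on $n$ or $c_0$.

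Consider two solutions with itinerary $\mathbf w$, from $t_-$ to $t$ and from $t$ to $t_+$. They form one orbit of $f_c$ if and only if
$$S(t,t_+,c)+U(t_-,t,c)=p(t)+c.\tag{6.5}$$
The reversal $x_j\mapsto\bar x_{n-j}$ preserves the itinerary $\mathbf w$. By uniqueness,
$$U(y,t,c)=\overline{S(\bar t,\bar y,\bar c)}.\tag{6.6}$$
For the same reason, the conjugate of $M(t_*,t_*,c_*)$ is this matrix with its indices reversed. So $\lambda=1/\det M(t_*,t_*,c_*)$ is real. By (6.2),
$$(2\Lambda)^{-(n-1)}\le|\lambda|\le(2/\Lambda)^{n-1}.$$

We make the real change of variables
$$t=t_*+\frac{\lambda}{b_1}x,\qquad t_\pm=t_*+\frac\lambda{b_1}x_\pm,\qquad c=c(s)=c_*+\frac{\lambda^2}{b_1b_2}s,$$
with $|x|,|x_\pm|,|s|\le200$. For large $n$, the points $t,t_\pm$ lie in $\Delta_0$, and item 1 of the proposition holds.

By (6.6), the holomorphic function $p(t)+c-S(t,t_*,c)-U(t_*,t,c)$ equals $E(t,t_*,c)$ for real $t,c$. It is bounded independently of $n$. By Lemma 6.4 and Taylor's formula, it is therefore equal to
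$$\frac{\lambda^2}{b_1}\big(x^2+s+O(\lambda)\big).$$
By (6.2) and (6.3),
$$S(t,t_+,c)-S(t,t_*,c)=\frac{\lambda^2}{b_1}\big(\bar\kappa^nx_++O(\lambda)\big),\qquad U(t_-,t,c)-U(t_*,t,c)=\frac{\lambda^2}{b_1}\big(\kappa^nx_-+O(\lambda)\big).$$
So (6.5) becomes
$$\bar\kappa^nx_++\kappa^nx_-=x^2+s+O(\lambda).$$
By Rouché's theorem, for $(x,x_-,s)\in\mathbb D_{10}^3$ this equation has a unique solution $x_+\in\mathbb D_{200}$, and the solution is holomorphic. Define
$$g_s(x,x_-)=(x_+,x),\qquad \Psi_s(x,x_-)=\big(t,\ \bar\kappa\,U(t_-,t,c)\big).$$
Then $g_s=Q_{n\pi\beta,s}+O(\lambda)$. The orbit of $\Psi_s(x,x_-)$ follows the itinerary $\mathbf w$ and reaches $\Psi_s(x_+,x)$ at time $n$. This proves items 2, 3 and 4.

By (6.2) and (6.3), the derivative of $U(t_-,t,c)$ with respect to $t_-$ is $\kappa^n\lambda(1+O(\lambda))$. So $\Psi_s$ is injective, and $\det D\Psi_s$ is a constant times $e^{\chi_s}$, with $\chi_s=O(\lambda)$. Since $\det Df_c^n=e(n\beta)$, the second identity in (2.3) holds with $e(n\beta)$.

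Finally, by (6.6), equation (6.5) is invariant under $(x_-,x,x_+,s)\mapsto(\bar x_+,\bar x,\bar x_-,\bar s)$. By uniqueness of its solution, this gives the first identity in (2.3). Hence $g_s$ is admissible. ∎

## 7. Transformations on crowns

We prove Proposition 4.2.

### 7.1. Cohomological equation

Expand $\phi=\sum_{k\in\mathbb Z,\,l\ge0}\phi_{kl}(t)\,e(kz)w^l$, with $\phi_{kl}=(\phi^1_{kl},\phi^2_{kl})$. Cauchy's estimates give $|\phi_{kl}|\le\varepsilon e^{-2\pi|k|r}r^{-l}$. Put $m(t)=(\phi^1_{00}(t),\phi^2_{01}(t))$, so that $|m|\le\varepsilon$. We solve
$$h\circ L-DL\cdot h=\phi-T_{m(t)}\tag{7.1}$$
term by term. The divisors in the two components are
$$e(k\alpha+l\beta)-1\qquad\text{and}\qquad e(\beta)\big(e(k\alpha+(l-1)\beta)-1\big).$$
They vanish only for the two terms which we have subtracted. The others have modulus at least $4\gamma(|k|+l+1)^{-\tau}$.

Summing the series on $\mathcal C_{r-\varsigma/2}$ gives $|h|\le C(\tau)\gamma^{-1}\varsigma^{-\tau-2}\varepsilon$. Hence, for a suitable $C_1\geq108$,
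$$|h|\le\mu\varsigma,\qquad |Dh|\le\mu\qquad\text{on }\mathcal C_{r-\varsigma},$$
and $h$ is holomorphic in $t$. The assumption on $\mu$ implies $\mu\le\frac14$ and $27\varepsilon\le\varsigma$.

### 7.2. The new perturbation

Put $G=\mathrm{Id}+h$. On the lift of $\mathcal C_{r-\varsigma}$, which is convex, we have $|G(P)-G(P')|\ge\frac34|P-P'|$. By contraction, the image of $G$ contains $\mathcal C_{r-2\varsigma}$. Since $|\mathcal F_t-L|\le25\varepsilon$, the map $G^{-1}\circ\mathcal F_t\circ G$ is defined on $\mathcal C_{r-4\varsigma}$.

Let $t'=t+m(t)$, so that $|T_{t'}|\le27\varepsilon$. By (7.1),
$$\mathcal F_t\circ G-G\circ(L+T_{t'})=(0,t_2h_2)+(\phi\circ G-\phi)-\big(h\circ(L+T_{t'})-h\circ L\big).$$
On $\mathcal C_{r-4\varsigma}$, the three terms are bounded by $8\mu\varepsilon$, $\mu\varepsilon$ and $27\mu\varepsilon$. Therefore
$$|G^{-1}\circ\mathcal F_t\circ G-L-T_{t'}|\le48\mu\varepsilon\le q\varepsilon.$$

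By Cauchy's estimate, $|Dm|\le\frac14$ for $|t|\le4\varepsilon$. So, for $|t'|<8q\varepsilon\le3\varepsilon$, the equation $t=t'-m(t)$ has a unique solution $t=\Pi(t')$ with $|t|\le4\varepsilon$, and $\Pi$ is holomorphic. Let $G_{t'}$ be the map $G$ at the parameter $\Pi(t')$. Then
$$\mathcal F^+_{t'}=G_{t'}^{-1}\circ\mathcal F_{\Pi(t')}\circ G_{t'}$$
is a family of size $(r-4\varsigma,q\varepsilon)$. ∎
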